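\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newtheorem*{notation}{Notation}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fkn}{\mathfrak{n}}
\newcommand{\fkc}{\mathfrak{c}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\eps}{\varepsilon}

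\begin{document}
\title{Typical classes and characters of the unitriangular group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Supercharacter theory replaces the conjugacy classes and irreducible characters of the unitriangular group $U_n(q)$, whose classification is wild, by coarser objects. This work determines how the classes and irreducible characters themselves typically behave when $q$ is fixed and $n\to\infty$. We show that the centralizer of a random element of $U_n(q)$ is almost all of its centralizer in $\GL_n(q)$, and that the base $q$ logarithm of its order is asymptotically normal, with mean $\frac{q+1}{q-1}n$ and variance $\frac{4q}{(q-1)^2}n$. We then obtain an asymptotic formula for $\sum_\chi\chi(1)^s$ for every real $s>1$, and one for the number of irreducible characters of degree $q^e$ in a range of order $n$ values of $e$. This range accounts for almost all of the regular representation. Finally, we prove that all but an exponentially small proportion of these characters violate Kirillov's character formula, and that the values of a Plancherel random irreducible character require roots of unity of order comparable to $\sqrt{\log n}$.
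\end{abstract}

\section{Introduction}

Let $U_n(q)$ be the group of $n\times n$ unipotent upper triangular matrices over $\FF_q$. No description of its conjugacy classes or irreducible characters for all $n$ is expected. Andr\'e \cite{An95} and Yan \cite{Ya01} found a workable substitute, which Diaconis and Isaacs \cite{DI08} extended to the \emph{supercharacter theory} of an arbitrary algebra group. Marberg \cite{Ma11a} developed the analogues in this theory of normal subgroups, Clifford's theorem, and the method of little groups.

Much less is known about the objects being approximated. The irreducible character degrees of $U_n(q)$ are powers of $q$ \cite{Is95}, and the largest is $q^{\mu(n)}$, where $\mu(n)=\lfloor (n-1)^2/4\rfloor$. The problem of finding the number $N_{n,e}(q)$ of irreducible characters of degree $q^e$ goes back to Lehrer \cite{Leh74}. It has been solved for $n\le 13$ \cite{Ev11}, for $e\le 8$ \cite{Ma11b}, and for $e\ge\mu(n)-2$ \cite{Is07,Le10}; see \cite{IV26} for recent work on the largest orbits in other types and \cite{PS15} for class numbers. When $q$ is fixed and $n$ is large, the characters of these extreme degrees make up a vanishing part of the regular representation. As for character values, Kirillov \cite{Ki95} conjectured that the orbit method gives all of them. This is false \cite{IK98,Ma12}, but the known counterexamples are special constructions which leave open how common the failure is.

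For the symmetric group one has, besides a classification, a statistical theory describing a random element and a random irreducible character \cite{VK85,Bu12}. For $U_n(q)$ such results have concerned invariants which can be classified. Borodin \cite{Bo99}, following Kirillov, proved limit theorems for the Jordan type of a random element, that is, for its class in $\GL_n(q)$. De Stavola \cite{DS18} found the limit shape of a random supercharacter. The goal of this paper is a statistical theory for the actual conjugacy classes and irreducible characters of $U_n(q)$.

Section \ref{prelim} reviews algebra groups and little groups, and proves an inequality for sums of character degrees.

Section \ref{classes} treats conjugacy classes. We show that a typical $g\in U_n(q)$ has nearly the same centralizer in $U_n(q)$ as in $\GL_n(q)$, and deduce that
\[ \log_q|C_{U_n(q)}(g)| \approx \frac{q+1}{q-1}\,n+\frac{2\sqrt{qn}}{q-1}\,Z, \]
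where $Z$ is a standard normal variable. It follows that a typical class fills a fraction of about $q^{-n/(q-1)}$ of its superclass.

In Section \ref{factor} we apply the method of little groups to a large abelian supernormal subgroup, and so encode each irreducible character as a word in smaller pieces. Classifying the pieces is still wild. Section \ref{count} shows that this does not matter asymptotically, because large pieces are exponentially rare. We obtain asymptotic formulas for $\sum_\chi \chi(1)^s$ when $s>1$ and for $N_{n,e}(q)$, as well as a central limit theorem for the Plancherel measure. The constants here are defined by convergent series, and we have no closed form for them in general.

Finally, Section \ref{values} shows that the ``exotic'' characters of \cite{Ma12} are the rule. Among the characters of any degree to which our asymptotic formula applies, only an exponentially small proportion obey Kirillov's formula or are real valued. We also find the order of magnitude of the conductor of a typical character.

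\section{Preliminaries}\label{prelim}

Throughout, $q$ is a fixed power of a prime $p$, and all implied constants may depend on $q$. We write $U_n=U_n(q)$ and let $\fkn_n$ be the algebra of strictly upper triangular $n\times n$ matrices over $\FF_q$. We say that $X_n=O(f(n))$ \emph{in probability} if the random variables $X_n/f(n)$ are tight.

\subsection{Algebra Groups and Superclasses}\label{alg}

An \emph{algebra group} is a group $1+\fkn$, where $\fkn$ is a finite dimensional nilpotent associative $\FF_q$-algebra. Its \emph{superclasses} are the sets $\{1+uXv: u,v\in 1+\fkn\}$ for $X\in\fkn$. An algebra subgroup is \emph{supernormal}, meaning a union of superclasses, exactly when it comes from a two-sided ideal \cite[Proposition 3.1]{Ma11a}. Each superclass of $U_n$ contains a unique element $1+X$ such that $X$ has at most one nonzero entry in each row and column \cite{Ya01}.

Every irreducible character $\psi$ of an algebra group $H$ has degree a power of $q$ \cite[Theorem A]{Is95}. Its \emph{defect} is the integer $d(\psi)=\log_q(|H|/\psi(1))$. Since $\psi(1)^2\le |H|$, we have
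\begin{equation}\label{defect}
\tfrac12\log_q|H|\le d(\psi)\le\log_q|H|.
\end{equation}

Fix a nontrivial character $\theta:\FF_q^+\to\CC^\times$. The \emph{Kirillov function} of a coadjoint orbit $\Omega\subset\fkn^*$ is
\[ 1+X\mapsto |\Omega|^{-1/2}\sum_{\lambda\in\Omega}\theta(\lambda(X)). \]
As $|\Omega|$ is an even power of $q$, this function has values in $\QQ(\zeta_p)$, where $\zeta_r=e^{2\pi i/r}$. The same holds if $X\mapsto 1+X$ is replaced by any other bijection $\fkn\to1+\fkn$, such as a truncated exponential.

\subsection{Sums of Degrees}

For a finite group $G$ and a real number $s$, let
\[ W_s(G)=\sum_{\chi\in\Irr(G)}\left(\frac{\chi(1)}{|G|}\right)^s. \]
This is multiplicative on direct products. The following lemma will let us estimate $W_s(G)$ without knowing the characters of $G$.

\begin{lemma}\label{index}
If $H\subset G$ has index $j$ and $s>1$, then $W_s(G)\le j^{-\min(s-1,1)}\,W_s(H)$.
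\end{lemma}

\begin{proof}
Let $m_{\chi\psi}$ be the multiplicity of $\psi\in\Irr(H)$ in the restriction of $\chi\in\Irr(G)$. Then $\chi(1)=\sum_\psi m_{\chi\psi}\psi(1)$ and $\sum_\chi m_{\chi\psi}\chi(1)=j\psi(1)$. If $m_{\chi\psi}\ne0$ then $\psi(1)\le\chi(1)\le j\psi(1)$, so $\chi(1)^{s-2}\le j^{\max(0,s-2)}\psi(1)^{s-2}$. Therefore
\[ \sum_\chi\chi(1)^s=\sum_\psi\psi(1)\sum_\chi m_{\chi\psi}\,\chi(1)\,\chi(1)^{s-2}\le j^{\max(1,s-1)}\sum_\psi\psi(1)^s. \]
Now divide by $|G|^s=j^s|H|^s$.
\end{proof}

\subsection{Little Groups}\label{little}

Let $G=\Gamma\ltimes A$ with $A$ abelian. Choose representatives $\tau$ of the $\Gamma$-orbits on $\Irr(A)$, and let $S_\tau\subset\Gamma$ be their stabilizers. The characters
\[ \Ind_{S_\tau A}^G(\psi\otimes\tau),\qquad\text{for }\psi\in\Irr(S_\tau), \]
are irreducible and distinct, and they exhaust $\Irr(G)$ \cite[Proposition 25]{Se77}. Here $(\psi\otimes\tau)(sa)=\psi(s)\tau(a)$. The supercharacter version of this statement is \cite[Theorem 6.1]{Ma11a}.

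\section{Typical Conjugacy Classes}\label{classes}

The centralizer of a unipotent element in $\GL_n(q)$ is determined by its Jordan type. Its centralizer in $U_n$ is not, and may be far smaller. Our first theorem says that typically the difference is negligible.

\begin{theorem}\label{class-thm}
Let $g$ be a uniformly random element of $U_n(q)$.
\begin{enumerate}
\item[(1)] With probability $1-O(n^{-2})$, the index of $C_{U_n(q)}(g)$ in $C_{\GL_n(q)}(g)$ is at most $q^{O((\log n)^4)}$.
\item[(2)] As $n\to\infty$, the random variable
\[ \frac{q-1}{2\sqrt{qn}}\left(\log_q|C_{U_n(q)}(g)|-\frac{q+1}{q-1}\,n\right) \]
converges in distribution to a standard normal variable.
\end{enumerate}
\end{theorem}

\begin{notation}
Let $\cO=\FF_q[[t]]$. A finite $\cO$-module $M$ has \emph{type} $\lambda=(\lambda_1\ge\lambda_2\ge\cdots)$ if $M\cong\bigoplus_i\cO/t^{\lambda_i}$. We write $\ell(M)=\ell(\lambda)$ for the number of nonzero parts, and set
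\[ \nu(\lambda)=\sum_{i\ge1}(i-1)\lambda_i=\sum_{i\ge1}\sum_{j>i}\lambda_j,\qquad e(M)=\dim\End_\cO(M)=|\lambda|+2\nu(\lambda). \]
Given $g=1+X\in U_n$, let $V$ be $\FF_q^n$ with $t$ acting as $X$, and let $V_k$ be the submodule spanned by the first $k$ basis vectors. Define
\[ \fkc=\{Y\in\fkn_n:XY=YX\},\qquad \Delta_k=e(V)-e(V_k)-e(V/V_k),\qquad\Delta=\max_{0\le k\le n}\Delta_k. \]
Thus $C_{U_n}(g)=1+\fkc$ and $|C_{\GL_n(q)}(g)|\le q^{e(V)}$.
\end{notation}

An endomorphism of $V$ must satisfy about $n^2/2$ linear conditions to lie in $\fkc$. The next lemma handles them all at once, by examining each $V_k$ separately.

\begin{lemma}\label{det-lemma}
For every $g\in U_n$ we have $0\le e(V)-\dim\fkc\le(\Delta+1)\,\ell(V)^2$.
\end{lemma}

\begin{proof}
Let $E=\End_\cO(V)$, and let $E_k$ be the $\cO$-submodule of maps preserving $V_k$. Then $E_k$ is the kernel of $Y\mapsto XY-YX$ on the space of all linear maps preserving $V_k$. This operator descends to the quotient $\End_{\FF_q}(V_k)\oplus\End_{\FF_q}(V/V_k)$, where its kernel has dimension $e(V_k)+e(V/V_k)$. The nullity of an operator is the dimension of its cokernel, so it cannot increase on passing to a quotient. Hence $\dim E/E_k\le\Delta_k$, and so $t^\Delta E\subset E_k$ for every $k$.

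Since $tV_k\subset V_{k-1}$, it follows that $t^{\Delta+1}E\subset\fkc\subset E$. The $\cO$-module $E$ is generated by $\ell(V)^2$ elements, so $\dim E/t^{\Delta+1}E\le(\Delta+1)\ell(V)^2$.
\end{proof}

From now on $g$ is uniformly random.

\begin{lemma}\label{rank-lemma}
We have $\EE\,q^{\ell(V)}\le nq$. Hence $\PP(\ell(V)>r)\le nq^{-r}$ for all integers $r\ge0$.
\end{lemma}

\begin{proof}
If $v\in V_j-V_{j-1}$ then $Xv$ is uniform in $V_{j-1}$. So the expected size of $\ker X$, which has $q^{\ell(V)}$ elements, is $1+n(q-1)$.
\end{proof}

We next show that the type of a random extension is close to the sum of the types of its factors. A similar near additivity underlies Van Peski's results on products of $p$-adic matrices \cite{VP21}.

\begin{lemma}\label{ext-lemma}
Let $0<k<n$ and let $r,y$ be positive integers. The probability that $\ell(V_k)\le r$, $\ell(V/V_k)\le r$, and $\Delta_k>4ry$ is $O(rq^{-y/2})$.
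\end{lemma}

\begin{proof}
Condition on the two diagonal blocks of $X$. Suppose that $V_k$ and $V/V_k$ have types $\gamma$ and $\delta$, each with at most $r$ parts. The class of $V$ in $\Ext^1_\cO(V/V_k,V_k)$ is a surjective linear function of the remaining block of $X$, so it is uniformly distributed. For $\xi\in\Mat_r(\cO)$, the cokernel of
\[ M=\begin{pmatrix}\mathrm{diag}(t^{\gamma_1},\dots,t^{\gamma_r})&\xi\\0&\mathrm{diag}(t^{\delta_1},\dots,t^{\delta_r})\end{pmatrix} \]
is an extension of $V/V_k$ by $V_k$, and its class is a surjective additive function of $\xi$. We may therefore take the type $\lambda$ of $V$ to be that of $\mathrm{coker}\,M$, with $\xi$ distributed by Haar measure.

Let $v_i$ be the $t$-adic valuation of the upper left $i\times i$ minor of $\xi$. For $i\le r$, delete columns $1,\dots,i$ and rows $r+1,\dots,r+i$ of $M$. The resulting minor has valuation $v_i+\sum_{j>i}(\gamma_j+\delta_j)$. The least valuation of a minor of this size is $\sum_{j>i}\lambda_j$, so
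\[ \sum_{j>i}\lambda_j\le v_i+\sum_{j>i}(\gamma_j+\delta_j),\qquad\text{for }1\le i\le r. \]
The left side is at most $v_r$ when $r<i<2r$, and is zero when $i\ge2r$. Summing over $i$ gives
\[ \Delta_k=2\bigl(\nu(\lambda)-\nu(\gamma)-\nu(\delta)\bigr)\le4r\max_{i\le r}v_i. \]

It remains to bound $v_i$. An element of $\GL_i(\cO)$ carries the first column of a Haar random $i\times i$ matrix to $(t^{H_i},0,\dots,0)^T$, where $\PP(H_i\ge a)=q^{-ia}$. This leaves the other columns Haar distributed and independent of $H_i$. By induction, $v_i$ is distributed as a sum $H_1+\dots+H_i$ of independent variables, and
\[ \EE\,q^{v_i/2}\le\prod_{j\ge1}\frac{1-q^{-j}}{1-q^{1/2-j}}<\infty. \]
Thus $\PP(v_i>y)=O(q^{-y/2})$ uniformly in $i$, and the lemma follows.
\end{proof}

To find the distribution of $e(V)$, we use the growth rule of Kirillov and Borodin \cite{Ki95,Bo99} for the type $\lambda^{(k)}$ of $V_k$. Borodin's central limit theorem concerns finitely many parts of $\lambda^{(n)}$. We need all of them, so we give a direct argument.

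Write $V_k=\bigoplus_i\cO f_i$, where $f_i$ generates a summand of length $\lambda^{(k)}_i$. Column $k+1$ of $X$ is a uniform vector in $V_k$, congruent modulo $tV_k$ to $\sum_i c_if_i$ with $c_i\in\FF_q$. Extend $(c_i)$ to an infinite sequence of independent uniform elements of $\FF_q$, and let $G_k$ be its number of initial zeros. The variables $G_0,\dots,G_{n-1}$ are independent with $\PP(G_k\ge j)=q^{-j}$, and $G_k$ is independent of $\lambda^{(k)}$.

After modifying the new basis vector by an element of $V_k$, we may assume that $t$ sends it to $\sum_i c_if_i$. If this sum is nonzero, it can replace $f_{G_k+1}$ in the decomposition of $V_k$. If it is zero, the new vector spans a summand. In both cases, $\lambda^{(k+1)}$ arises by adding $1$ to the first part of $\lambda^{(k)}$ equal to $\lambda^{(k)}_{G_k+1}$, where parts equal to zero are allowed. Consequently
\begin{equation}\label{ties}
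0\le G_k-\bigl(\nu(\lambda^{(k+1)})-\nu(\lambda^{(k)})\bigr)\le\#\bigl\{1\le j\le G_k:\lambda^{(k)}_j=\lambda^{(k)}_{j+1}\bigr\}.
\end{equation}

\begin{lemma}\label{sum-lemma}
The variable $G_0+\dots+G_{n-1}-\nu(\lambda^{(n)})$ is nonnegative and has mean $O((\log n)^2)$.
\end{lemma}

\begin{proof}
Let $p_i=(q-1)q^{-i}$ for $i\ge1$. For a partition $\lambda$ of $k$, with $m_a$ parts equal to $a$, define
\[ P(\lambda)=\PP(\lambda^{(k)}=\lambda),\qquad M(\lambda)=k!\prod_i\frac{p_i^{\lambda_i}}{\lambda_i!},\qquad\Phi(\lambda)=\prod_{a\ge1}\prod_{j=1}^{m_a}(1-q^{-j}). \]
We claim that $P(\lambda)\Phi(\lambda)\le M(\lambda)$. Suppose that $\gamma$ arises from $\lambda$ by decreasing part $i$, which is the last of $m'$ equal parts of $\lambda$. It is then the first of $m''$ equal parts of $\gamma$, where $m''=\infty$ if $\gamma_i=0$. The step from $\gamma$ to $\lambda$ has probability $q^{1-i}(1-q^{-m''})$, and $\Phi(\lambda)/\Phi(\gamma)=(1-q^{-m'})/(1-q^{-m''})$. Summing over all such $\gamma$ and using induction on $k$, we get
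\[ P(\lambda)\Phi(\lambda)=\sum q^{1-i}(1-q^{-m'})P(\gamma)\Phi(\gamma)\le\sum m'p_iM(\gamma)=M(\lambda)\sum\frac{m'\lambda_i}{k}=M(\lambda). \]
Since $\Phi(\lambda)\ge q^{-\ell(\lambda)}$, we conclude that $P(\lambda)\le q^{\ell(\lambda)}M(\lambda)$.

Now $M(\lambda)$ is the probability that a multinomial vector $(a_i)$, with $k$ trials and cell probabilities $p_i$, equals $\lambda$. For this vector,
\[ \PP(a_j=a_{j+1})\le\EE\,q^{(a_{j+1}-a_j)/2}=\bigl(1-(\sqrt{p_j}-\sqrt{p_{j+1}})^2\bigr)^k\le\exp(-ckq^{-j}), \]
where $c=(q-1)(1-q^{-1/2})^2$. Lemma \ref{rank-lemma} with $r=\lceil3\log_qk\rceil$ then gives, for $k\ge2$,
\[ \PP\bigl(\lambda^{(k)}_j=\lambda^{(k)}_{j+1}\bigr)\le k^{-2}+qk^3\exp(-ckq^{-j}). \]
This is $O(k^{-2})$ if $q^{-j}\ge5\log k/(ck)$. The sum of $q^{-j}$ over the other $j$ is $O(\log k/k)$. Hence the right side of (\ref{ties}) has mean
\[ \sum_{j\ge1}q^{-j}\,\PP\bigl(\lambda^{(k)}_j=\lambda^{(k)}_{j+1}\bigr)=O(\log k/k). \]
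The terms with $k=0,1$ are bounded, and summing over $k<n$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class-thm}]
Take $r=\lceil3\log_qn\rceil$ and $y=\lceil8\log_qn\rceil$. Submodules and quotients of $V$ have at most $\ell(V)$ parts. By Lemmas \ref{rank-lemma} and \ref{ext-lemma}, we therefore have $\ell(V)\le r$ and $\Delta\le4ry$ with probability $1-O(n^{-2})$. In this event $e(V)-\dim\fkc=O((\log n)^4)$ by Lemma \ref{det-lemma}, which proves (1). Together with Lemma \ref{sum-lemma}, this gives
\[ \log_q|C_{U_n}(g)|=n+2(G_0+\dots+G_{n-1})+O((\log n)^4)\quad\text{in probability.} \]
Each $G_k$ has mean $1/(q-1)$ and variance $q/(q-1)^2$, so (2) follows from the classical central limit theorem.
\end{proof}

We can now measure how well superclasses approximate conjugacy classes.

\begin{corollary}
Let $g\in U_n(q)$ be uniformly random, with conjugacy class $\mathcal{C}^g$ and superclass $\cK^g$. Then $\log_q(|\cK^g|/|\mathcal{C}^g|)=\frac{n}{q-1}+O(\sqrt n)$ in probability.
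\end{corollary}

\begin{proof}
Reduce $X$ to the normal form of Section \ref{alg} one column at a time. After $k$ columns, exactly $\ell_k=\ell(V_k)$ of the first $k$ rows have no pivot, and the entries of column $k+1$ in these rows are independent and uniform. The lowest nonzero one, if any, is the next entry of the normal form. Read these entries from the bottom, extend them to an infinite uniform sequence, and let $G'_k$ be the number of initial zeros. The $G'_k$ are independent and distributed like the $G_k$, and
\[ \log_q(|U_n|/|\cK^g|)=\sum_{k=0}^{n-1}\min(G'_k+1,\ell_k). \]
Given the first $k$ columns, the mean of $G_k'+1-\min(G'_k+1,\ell_k)$ is $\frac{q}{q-1}q^{-\ell_k}$, and the mean of $\ell_{k+1}-\ell_k$ is $q^{-\ell_k}$. So replacing each minimum by $G'_k+1$ adds a nonnegative error of mean $\frac q{q-1}\EE\,\ell_n$, which is $O(\log n)$ by Lemma \ref{rank-lemma}. The sum is thus $\frac{q}{q-1}n+O(\sqrt n)$ in probability. Now compare with Theorem \ref{class-thm}.
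\end{proof}

\section{Factoring the Irreducible Characters}\label{factor}

For the rest of the paper, write $n=2m+\eps$ with $\eps\in\{0,1\}$. Then $\mu(n)=\binom m2+\binom{m+\eps}2$. We have $U_n=(U_m\times U_{m+\eps})\ltimes A$, where $A$ is the abelian supernormal subgroup supported on the upper right $m\times(m+\eps)$ block. We identify $A$ with the additive group of such matrices.

The characters of $A$ are the maps $\tau_\Lambda(X)=\theta(\mathrm{tr}(\Lambda^TXJ))$, where $\Lambda$ is an $m\times(m+\eps)$ matrix and $J$ is the antidiagonal permutation matrix of size $m+\eps$. Let $L_m$ be the group of lower unitriangular matrices. The map $(u,v)\mapsto(u^{-T},(JvJ)^{-T})$ identifies $U_m\times U_{m+\eps}$ with $L_m\times U_{m+\eps}$, and the action on $\Irr(A)$ becomes $(l,v)\cdot\Lambda=l\Lambda v^{-1}$. By Gaussian elimination, each orbit contains exactly one matrix with at most one nonzero entry in each row and column.

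Call a $0$-$1$ matrix $\pi$ of this kind a \emph{placement} of \emph{size} $m$. A \emph{labeling} of $\pi$ replaces its $1$'s by elements of $\FF_q^\times$. Rescaling rows shows that the stabilizer of any labeling is isomorphic to the algebra group
\[ S_\pi=\{(l,v)\in L_m\times U_{m+\eps}:l\pi=\pi v\}. \]

\begin{notation}
We identify a permutation $w\in\Sym_k$ with the square placement having $1$'s in the positions $(i,w(i))$. We write $U_w=S_w$ and let $\inv(w)$ be the number of inversions. For a placement $\pi$ of size $m$, let $\bar\pi$ be the permutation obtained by deleting the zero rows and columns, and put
\[ h(\pi)=\sum_{\text{zero rows }i}(m-i)+\sum_{\text{zero columns }j}(m+\eps-j). \]
The block diagonal sum of $w$ and $\pi$ is written $w\oplus\pi$.
\end{notation}

\begin{lemma}\label{stab-lemma}
The following hold.
\begin{enumerate}
\item[(1)] $U_w$ is isomorphic to the pattern group of lower unitriangular matrices whose off-diagonal entries are supported on $\{(i,i'):i>i',\ w(i)<w(i')\}$. Its order is $q^{\inv(w)}$.
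\item[(2)] $S_\pi$ has a subgroup of index $q^{h(\pi)}$ isomorphic to $U_{\bar\pi}$.
\item[(3)] $S_{w\oplus\pi}\cong U_w\times S_\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be the set of nonzero rows of $\pi$, and let $\pi(i)$ be the column containing the $1$ in row $i\in I$. Write $l=1+a$ and $v=1+b$. The equation $a\pi=\pi b$ says that
\[ a_{ii'}=b_{\pi(i)\pi(i')}\ \ (i,i'\in I),\qquad a_{ii'}=0\ \ (i\notin I,\ i'\in I),\qquad b_{jj'}=0\ \ (j\in\pi(I),\ j'\notin\pi(I)). \]
There are thus three kinds of free parameters: the $a_{ii'}$ with $i,i'\in I$ forming an inversion, the $a_{ii'}$ with $i>i'$ and $i'\notin I$, and the $b_{jj'}$ with $j<j'$ and $j\notin\pi(I)$. The last two kinds number $h(\pi)$, and setting them to zero defines a subgroup isomorphic to $U_{\bar\pi}$. This proves (1) and (2). For $w\oplus\pi$, no free parameter has one index in each summand, which gives (3).
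\end{proof}

A nonempty permutation is \emph{indecomposable} if it is not a sum of two nonempty permutations. A placement is \emph{reduced} if it is not of the form $w\oplus\pi$ with $w$ a nonempty permutation. In particular, the placement of size zero is reduced.

A \emph{block} is a labeled indecomposable permutation $w$ together with a character $\psi\in\Irr(U_w)$. A \emph{core} is a labeled reduced placement $\pi$ together with a character $\psi\in\Irr(S_\pi)$. The size of a block or core is that of its placement, and its defect is $d(\psi)$.

\begin{theorem}\label{factor-thm}
There is a bijection from $\Irr(U_{2m+\eps})$ to the set of sequences consisting of any number of blocks followed by one core, with total size $m$. It has the following properties.
\begin{enumerate}
\item[(1)] The sum of the defects in the sequence of $\chi$ is $D(\chi)\overset{\mathrm{def}}=\mu(n)-\log_q\chi(1)$.
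\item[(2)] An automorphism of $\overline\QQ$ fixing $\zeta_p$ fixes $\chi$ if and only if it fixes every character in the sequence of $\chi$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Section \ref{little}, the characters $\chi$ correspond to pairs consisting of a labeled placement $\pi$ and a character $\psi\in\Irr(S_\pi)$, and $\chi(1)=q^{\mu(n)}\psi(1)/|S_\pi|$. The placement $\pi$ is uniquely a sum of indecomposable permutations followed by a reduced placement. By Lemma \ref{stab-lemma}, the group $S_\pi$ is the corresponding direct product, and $\psi$ factors accordingly. This gives the bijection and (1). An automorphism fixing $\zeta_p$ fixes each $\tau_\Lambda$, so it acts on the pair only through $\psi$. This gives (2).
\end{proof}

\begin{remark}
The inversions of $w$ are the crossings of the associated set partition. That crossings govern the constituents of a supercharacter is shown in \cite{Ma11b}.
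\end{remark}

Let $B(x,u)$ and $C_\eps(x,u)$ be the sums of $x^{\text{size}}u^{\text{defect}}$ over all blocks and over all cores, respectively. The theorem gives the formal identity
\begin{equation}\label{gf}
\sum_{m\ge0}\ \sum_{\chi\in\Irr(U_{2m+\eps})}x^mu^{D(\chi)}=\frac{C_\eps(x,u)}{1-B(x,u)}.
\end{equation}

\begin{example}\label{small}
The indecomposable permutations of size at most three are $1$, $21$, $231$, $312$, and $321$. The first four have abelian groups $U_w$, and $U_{321}\cong U_3$. Hence
\[ B(x,u)=(q-1)x+q(q-1)^2ux^2+(q-1)^3\bigl((2q^2+q-1)u^2+q^2u^3\bigr)x^3+\cdots. \]
The longest element of $\Sym_k$ is indecomposable and has $U_w\cong U_k$. So listing all blocks is no easier than the original problem.
\end{example}

\section{Counting Characters by Degree}\label{count}

For the symmetric group, the degrees which matter in the regular representation are smaller than $\sqrt{n!}$ by a factor $e^{\Theta(\sqrt n)}$ \cite{VK85,Bu12}. The following theorem locates the corresponding degrees of $U_n(q)$, and counts the characters of each degree in a much wider range.

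\begin{theorem}\label{degree-thm}
Fix a real number $s>1$. There are positive constants $\rho,\alpha,\sigma,c_0,c_1$, depending only on $q$ and $s$, such that the following hold as $n=2m+\eps\to\infty$.
\begin{enumerate}
\item[(1)] For some $\delta>0$,
\[ \sum_{\chi\in\Irr(U_n(q))}\chi(1)^s=c_\eps\,\rho^m\,q^{s\mu(n)}\bigl(1+O(e^{-\delta n})\bigr). \]
\item[(2)] Uniformly over all integers $d$,
\[ N_{n,\,\mu(n)-d}(q)=\frac{c_\eps\,\rho^m\,q^{sd}}{\sigma\sqrt{2\pi m}}\left(\exp\left(-\frac{(d-\alpha m)^2}{2\sigma^2m}\right)+o(1)\right). \]
\item[(3)] The function $\alpha=\alpha(s)$ is continuous and strictly decreasing on $(1,\infty)$, and tends to $0$ as $s\to\infty$. At $s=2$ we have $\rho=q$, $c_0=c_1=1$, and $\frac1{2(q-1)}\le\alpha\le\frac1{q-1}$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (3), part (2) is an asymptotic formula for $N_{n,\mu(n)-d}(q)$ whenever $d=am+O(\sqrt m)$ with $0<a<\lim_{s\downarrow1}\alpha(s)$.

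Part (1) fails for every $s<1$. Indeed, some $w\in\Sym_m$ has $U_w$ abelian of order $q^{\lfloor m^2/4\rfloor}$, and its characters contribute at least $q^{s\mu(n)+(1-s)\lfloor m^2/4\rfloor}$ to the sum. We do not treat the case $s=1$.
\end{remark}

When $s=2$, the permutations below are weighted by the Mallows measure, whose decomposition into indecomposable pieces is studied in \cite{BB17}. For other $s$ the weights depend on unknown character degrees, and we control them by Lemma \ref{index}.

\begin{notation}
Fix $s>1$ and let $\tau=q^{-\min(s-1,1)}<1$. Constants may now depend on $s$. Put
\[ a_k=(q-1)^k\sum_{w\in\Sym_k}W_s(U_w), \]
and let $b_k$ and $\kappa_k$ be the coefficients of $x^k$ in $B(x,q^{-s})$ and $C_\eps(x,q^{-s})$. Thus $b_k$ is the part of $a_k$ coming from indecomposable permutations, and $\sum_ka_kx^k=1/(1-B(x,q^{-s}))$.
\end{notation}

\begin{lemma}\label{growth-lemma}
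There is a number $\rho\ge1$ such that $a_k\le\rho^k$ for all $k$ and $\sum_kb_k\rho^{-k}=1$.
\end{lemma}

\begin{proof}
A permutation $w\in\Sym_{k+l}$ is determined by the set $T=w(\{1,\dots,k\})$ together with the relative orders $w'\in\Sym_k$ and $w''\in\Sym_l$ of its first $k$ and last $l$ values. Write $T=\{t_1<\dots<t_k\}$. The number of inversions between the two parts is $\|T\|=\sum_i(t_i-i)$. The numbers $t_i-i$ form a partition of $\|T\|$ which determines $T$. So at most $p(j)$ sets have $\|T\|=j$, where $p(j)$ is the partition function.

By Lemma \ref{stab-lemma}, the group $U_{w'}\times U_{w''}$ is a subgroup of $U_w$ of index $q^{\|T\|}$. Lemma \ref{index} gives
\begin{equation}\label{shuffle}
W_s(U_w)\le\tau^{\|T\|}\,W_s(U_{w'})\,W_s(U_{w''}),
\end{equation}
with equality when $\|T\|=0$. Hence $a_ka_l\le a_{k+l}\le Ka_ka_l$, where $K=\sum_jp(j)\tau^j<\infty$. By Fekete's lemma, $\rho=\lim a_k^{1/k}$ exists and $\rho^k/K\le a_k\le\rho^k$. Also $\rho\ge a_1=q-1$. Since $\sum_ka_kx^k\to\infty$ as $x\uparrow1/\rho$, we have $B(1/\rho,q^{-s})=1$.
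\end{proof}

The essential point is that large blocks and cores are exponentially rare.

\begin{lemma}\label{gap-lemma}
The sequences $\bar b_k=b_k\rho^{-k}$ and $\bar\kappa_k=\kappa_k\rho^{-k}$ decay exponentially.
\end{lemma}

\begin{proof}
Keep the notation of the previous proof, and suppose that $w$ is indecomposable. Let $i$ be the size of the first indecomposable summand of $w'$. If $i<k$, then there are positions $x\le i<y$ with $w(y)<w(x)$, and necessarily $y>k$. The value $w(y)$ is then smaller than each of $w(i+1),\dots,w(k)$. So $\|T\|\ge k-i$ in all cases. Symmetrically, $\|T\|\ge l-j$, where $j$ is the size of the last summand of $w''$.

Put $\eta=\tau^{1/4}$ and $K'=\sum_jp(j)\tau^{j/2}$. For fixed $w'$ and $w''$, the sum of $\tau^{\|T\|}$ over the sets $T$ making $w$ indecomposable is at most $K'\eta^{k-i}\eta^{l-j}$. The permutations in $\Sym_k$ whose first summand has size $i$ contribute $b_ia_{k-i}\le\bar b_i\rho^k$ to $a_k$, and likewise for last summands. So (\ref{shuffle}) gives
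\[ \bar b_{k+l}\le K'\beta_k\beta_l,\qquad\text{where }\beta_k=\sum_{i=1}^k\bar b_i\,\eta^{k-i}. \]
It follows that
\[ \beta_{k+l}=\eta^l\beta_k+\sum_{j=1}^l\bar b_{k+j}\,\eta^{l-j}\le\beta_k\Bigl(\eta^l+K'\sum_{j=1}^l\beta_j\,\eta^{l-j}\Bigr). \]
As $\sum\bar b_i=1$, we have $\beta_j\to0$, so the last factor is at most $1/2$ for some $l$. Therefore $\beta_k$ decays exponentially, and so does $\bar b_k\le\beta_k$.

Now let $\pi$ be a reduced placement of size $k\ge1$. It is determined by $\bar\pi$ and its sets of zero rows and columns. Lemmas \ref{index} and \ref{stab-lemma} give $W_s(S_\pi)\le\tau^{h(\pi)}W_s(U_{\bar\pi})$. Let $i$ be the size of the first summand of $\bar\pi$, with $i=0$ if $\bar\pi$ is empty. If $i>0$, then one of the first $i$ rows or columns of $\pi$ is zero, since otherwise that summand would split off $\pi$. If $i=0$, then the first row is zero. In both cases $h(\pi)\ge k-i-1$.

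The sum of $\tau^{h/2}$ over all choices of zero rows and columns is at most $K''=\prod_{j\ge0}(1+\tau^{j/2})^2$. Set $\bar b_0=1$. For each such choice, the sum of $(q-1)^{\mathrm{rank}\,\pi}W_s(U_{\bar\pi})$ over the $\bar\pi$ with a given $i$ is at most $\bar b_i\rho^k$, because $\rho\ge1$. Hence
\[ \bar\kappa_k\le K''\sum_{i=0}^k\bar b_i\,\tau^{(k-i-1)/2}, \]
which decays exponentially.
\end{proof}

What remains is a standard analysis of a simple pole, as in \cite[Chapter IX]{FS09}.

\begin{proof}[Proof of Theorem \ref{degree-thm}]
Let $x_0=1/\rho$ and $u_0=q^{-s}$. By Lemma \ref{gap-lemma}, the series $B$ and $C_\eps$ converge at $(x,u_0)$ for some $x>x_0$. The same lemma, applied to some $s'\in(1,s)$, shows that they converge at a point with positive coordinates and $u>u_0$. By H\"older's inequality they converge at a point with $x>x_0$ and $u>u_0$.

Give a block or core of size $k$ and defect $d$ the \emph{weight} $\omega=x_0^ku_0^d$. By Lemma \ref{growth-lemma}, the weights of blocks form a probability distribution. Let $\mathsf{k}$ and $\mathsf{d}$ be the size and defect of a random block. We have just seen that they have exponential moments.

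By Example \ref{small}, the pair $(\mathsf k,\mathsf d)$ takes the values $(1,0)$ and $(2,1)$. This has two consequences. First, $(x_0,u_0)$ is the only solution of $B(x,u)=1$ with $|x|\le x_0$ and $|u|=u_0$. Second, if we define
\[ \alpha=\frac{\EE\,\mathsf d}{\EE\,\mathsf k},\qquad\sigma^2=\frac{\EE(\mathsf d-\alpha\mathsf k)^2}{\EE\,\mathsf k},\qquad c_\eps=\frac{C_\eps(x_0,u_0)}{\EE\,\mathsf k}, \]
then all three are positive.

By the implicit function theorem, there is an analytic function $\Psi$ near $0$ with $\Psi(0)=0$ and $B(x_0e^{-\Psi(z)},u_0e^z)=1$. This equation reads $\EE\exp(z\mathsf d-\Psi(z)\mathsf k)=1$. Differentiating it twice gives $\Psi'(0)=\alpha$ and $\Psi''(0)=\sigma^2$.

Let $F_m(u)=\sum_{\chi\in\Irr(U_n)}u^{D(\chi)}$, which is the coefficient of $x^m$ in (\ref{gf}). For small real $\varphi$, Rouch\'e's theorem shows that $1-B(x,u_0e^{i\varphi})$ has exactly one zero in a fixed disc of radius greater than $x_0$, namely $x_0e^{-\Psi(i\varphi)}$. For the other $\varphi\in[-\pi,\pi]$, compactness gives a fixed disc of radius greater than $x_0$ containing no zero. So there are $\varphi_0,\delta>0$ and a continuous function $c(\varphi)$ with $c(0)=c_\eps$ such that, uniformly in $\varphi$,
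\[ \rho^{-m}F_m(u_0e^{i\varphi})=\begin{cases}c(\varphi)e^{m\Psi(i\varphi)}+O(e^{-\delta n}),&\text{if }|\varphi|\le\varphi_0,\\ O(e^{-\delta n}),&\text{if }\varphi_0<|\varphi|\le\pi.\end{cases} \]
Taking $\varphi=0$ proves (1). For (2), we have
\[ N_{n,\mu(n)-d}(q)\,q^{-sd}=\frac1{2\pi}\int_{-\pi}^\pi F_m(u_0e^{i\varphi})e^{-id\varphi}\,d\varphi. \]
Here $\Psi(i\varphi)=i\alpha\varphi-\sigma^2\varphi^2/2+O(\varphi^3)$, and we may choose $\varphi_0$ so that $\mathrm{Re}\,\Psi(i\varphi)\le-\sigma^2\varphi^2/4$ for $|\varphi|\le\varphi_0$. After the substitution $\varphi=y/\sqrt m$, dominated convergence gives (2). The error is uniform in $d$ because $d$ enters only through a factor of modulus one.

For small real $z$ we have $\rho(s-z/\log q)=\rho(s)e^{\Psi(z)}$, since $1/\rho$ is the unique positive root of $B=1$. Hence $\log\rho(s)$ is analytic, with derivative $-\alpha\log q$, and $\alpha'(s)=-\sigma^2\log q<0$. As $\log\rho\ge0$, the function $\alpha$ must tend to $0$.

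At $s=2$, the sum in (1) is $|U_n|=q^{2\mu(n)+m}$, so $\rho=q$ and $c_\eps=1$. Moreover $W_2(U_w)=q^{-\inv(w)}$. For $y$ near $1$, the numbers
\[ (q-1)^k\sum_{w\in\Sym_k}(y/q)^{\inv(w)}=(q-1)^k\prod_{j=1}^k\frac{1-(y/q)^j}{1-y/q} \]
have exponential growth rate $(q-1)/(1-y/q)$. Let $\mathsf i$ be the number of inversions of a random block. By (\ref{defect}) we have $\mathsf i/2\le\mathsf d\le\mathsf i$, so $\mathsf i$ has exponential moments. Arguing as for $\mathsf d$, the ratio $\EE\,\mathsf i/\EE\,\mathsf k$ is the logarithmic derivative of this growth rate at $y=1$, which is $1/(q-1)$. This gives the bounds on $\alpha$.
\end{proof}

Let $\PP_s$ be the probability measure on $\Irr(U_n)$ proportional to $\chi(1)^s$, so that $\PP_2$ is the Plancherel measure. Parts (1) and (2) of the theorem form a local limit theorem for $D(\chi)$ under $\PP_s$. In particular, we have the following.

\begin{corollary}\label{clt}
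Under $\PP_s$, the variable $\bigl(\log_q\chi(1)-\mu(n)+\alpha m\bigr)/(\sigma\sqrt m)$ converges in distribution to a standard normal variable.
\end{corollary}

Higman \cite{Hi60} showed that $U_n(q)$ has at least $q^{n^2/12+O(n)}$ conjugacy classes. Very few of them, and very few characters, are needed to account for most of the group.

\begin{corollary}
Fix $0<\eta<1$.
\begin{enumerate}
\item[(1)] The least number of conjugacy classes whose union has at least $\eta|U_n(q)|$ elements is $q^{\frac{q+1}{q-1}n+O(\sqrt n)}$.
\item[(2)] The least size of a set of irreducible characters with Plancherel measure at least $\eta$ is $q^{(\frac12+\alpha(2))n+O(\sqrt n)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The class of $g$ has measure $1/|C_{U_n}(g)|$, and $\chi$ has Plancherel measure $q^{-m-2D(\chi)}$. Let $an$ be the main term of the stated exponent. By Theorem \ref{class-thm} or Corollary \ref{clt}, there is a constant $T$ such that, for large $n$, all but $\frac12\min(\eta,1-\eta)$ of the measure lies on classes or characters whose individual measures are between $q^{-an-T\sqrt n}$ and $q^{-an+T\sqrt n}$. There are at most $q^{an+T\sqrt n}$ of these, and they have total measure at least $\eta$. Any set of measure at least $\eta$ contains at least $\frac\eta2q^{an-T\sqrt n}$ of them.
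\end{proof}

\section{Typical Character Values}\label{values}

For a character $\chi$ of a $p$-group, let $f(\chi)$ be the least power $r\ge p$ of $p$ such that $\chi$ has values in $\QQ(\zeta_r)$. All supercharacters have $f(\chi)=p$, and so does any character which is a Kirillov function. The main theorem of \cite{Ma12} states that if $r>1$ is a power of $p$ and $k>6r$, then $U_k(q)$ has an irreducible character with values in $\QQ(\zeta_{pr})$ but not in $\QQ(\zeta_r)$. Our last theorem shows that such behavior is typical.

\begin{theorem}\label{value-thm}
Fix $s>1$.
\begin{enumerate}
\item[(1)] There are constants $A_1,A_2>0$ such that $\PP_s\bigl(A_1\sqrt{\log n}\le f(\chi)\le A_2\sqrt{\log n}\bigr)\to1$.
\item[(2)] For each fixed power $r>1$ of $p$ there is $\delta>0$ such that $\PP_s(f(\chi)\le r)=O(e^{-\delta n})$. The probability that $\chi$ is real valued is also exponentially small.
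\item[(3)] Suppose that $e=\mu(n)-\alpha(s)m+O(\sqrt m)$. Among the irreducible characters of $U_n(q)$ of degree $q^e$, the proportion which are Kirillov functions or are real valued is exponentially small in $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{factor-thm}, $f(\chi)$ is the maximum of $f(\psi)$ over the blocks and the core of $\chi$. The probability $\PP_s(\chi)$ is the product of their weights $\omega$, divided by $z_m=\rho^{-m}F_m(u_0)$. By Theorem \ref{degree-thm}, the numbers $z_m$ are bounded above and away from zero.

Let $r>1$ be a power of $p$, and put $k=6r+1$. Choose a block $\beta$ consisting of the longest element of $\Sym_k$, any labeling, and a character $\psi$ of $U_k$ with $f(\psi)=pr$. Its weight $\omega$ satisfies
\[ 1\ge\omega\ge\rho^{-k}q^{-sk^2/2}\ge e^{-Cr^2} \]
for a constant $C$ independent of $r$. Write $\bar B(x)=B(x_0x,u_0)$ and $\bar C(x)=C_\eps(x_0x,u_0)$. The probability that $\beta$ does not occur in $\chi$ is $1/z_m$ times the coefficient of $x^m$ in
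\begin{equation}\label{avoid}
\frac{\bar C(x)}{1-(\bar B(x)-\omega x^k)},
\end{equation}
a series with nonnegative coefficients. By Lemma \ref{gap-lemma} there is a constant $L\geq 1$ such that $\bar C$ and $\bar B'$ are at most $L$ on $[1,1+1/L]$. At $x=1+\omega/(2L)$ we have $\bar B(x)-\omega x^k\le1-\omega/2$, so (\ref{avoid}) is at most $2L/\omega$ there. Therefore
\begin{equation}\label{absent}
\PP_s(f(\chi)\le r)\le\PP_s(\beta\text{ does not occur})=O\Bigl(\omega^{-1}\bigl(1+\tfrac{\omega}{2L}\bigr)^{-m}\Bigr).
\end{equation}

For fixed $r$, this proves the first claim in (2). If $p$ is odd, only the trivial character is real valued, and it has $f=p$. If $p=2$, take $r=2$. Then $\psi$ has values in $\QQ(i)$ but not in $\QQ$, so it is not real valued. By Theorem \ref{factor-thm}, neither is any $\chi$ in which $\beta$ occurs. This proves (2).

For (3), the measure $\PP_s$ is uniform on the characters of degree $q^e$. By Theorem \ref{degree-thm}, their total measure is at least a constant times $n^{-1/2}$. So (3) follows from (2).

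For the lower bound in (1), let $r$ be the largest power of $p$ with $e^{-Cr^2}\ge n^{-1/2}$. Then $r$ has order $\sqrt{\log n}$, and (\ref{absent}) tends to zero.

For the upper bound, we use the fact that a character of a group of exponent $r$ has values in $\QQ(\zeta_r)$. The core of $\chi$ has size $k$ with probability $a_{m-k}\rho^{-(m-k)}\bar\kappa_k/z_m=O(\bar\kappa_k)$. Its group has exponent at most $p(k+1)$. So by Lemma \ref{gap-lemma}, the core's character has $f=O(1)$ in probability.

Finally, suppose that a block with permutation $w$ has $f(\psi)>r$, where $r>1$ is a power of $p$. Then some element $1+X$ of the pattern group $U_w$ has $(1+X)^r=1+X^r\ne1$. Hence $w$ has a decreasing subsequence of length $r+1$, so $\inv(w)\ge r^2/2$, and $d(\psi)\ge r^2/4$ by (\ref{defect}). Since $\mathsf d$ has exponential moments, the total weight of such blocks is $O(e^{-\delta r^2})$ for some $\delta>0$. The expected number of occurrences in $\chi$ of a given block of size $k$ and weight $\omega$ is
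\[ \frac{\omega}{z_m}\sum_{i=0}^{m-k}a_i\rho^{-i}z_{m-k-i}=O(m\,\omega). \]
So the probability that some block of $\chi$ has $f(\psi)>r$ is $O(me^{-\delta r^2})$. This tends to zero when $r$ is the least power of $p$ exceeding $\sqrt{(2/\delta)\log n}$, which completes the proof.
\end{proof}

\end{document}
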